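\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Sp{\mathbb S}
\def\cF{\mathcal F}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\eps{\varepsilon}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Dimension-free restriction beyond Stein--Tomas]{Dimension-free Fourier restriction beyond the Stein--Tomas exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Write $1/p=1/2+c/(4d)$. In high dimensions the Stein--Tomas theorem for $\Sp^{d-1}$ stops at $c=4$, while Stein's restriction conjecture concerns $c>2$. For $3<c\le4$ we determine the norm of the restriction operator $L^p(\R^d)\to L^q(\Sp^{d-1})$ up to a factor independent of $d$, in a range of $q$ that contains $[1,p]$. Radial functions are extremal up to this factor. We also prove a dimension-free $\ell^2$ decoupling inequality for the paraboloid. The geometric input is Serre's determinant inequality for positive tensors.
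\end{abstract}
\maketitle

\section{Introduction}

Let $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$, and let $\sigma$ be surface measure. Denote by ${\bf R}(p\to q)$ the least constant in
\[
\|\widehat f\|_{L^q(\Sp^{d-1})}\le {\bf R}(p\to q)\|f\|_{L^p(\R^d)},
\]
and by ${\bf R}(p\to q;\mathrm{rad})$ the least constant when $f$ is radial. As $d$ grows, the interesting exponents accumulate at $2$. We therefore write
\begin{equation}\label{param}
\frac1p=\frac12+\frac c{4d},\qquad \frac1q=\frac12+\frac\gamma{4d}.
\end{equation}
The Stein--Tomas theorem \cite{To} covers $c\ge 4d/(d+1)$, and Stein's conjecture \cite{St} asserts that ${\bf R}(p\to p)<\infty$ for $c>2$. Up to errors $O(1/d)$, finiteness was proved for $c>3$ by Bourgain and Guth \cite{BG}, for $c>8/3$ by Guth \cite{Gu}, and for $c>28/11$ by Wang and Wu \cite{WW}. A proof of the whole conjecture was announced by OpenAI in 2026; see the account in \cite{Wa}. These are statements about a fixed dimension, and we use none of them.

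Oliveira e Silva and Wr\'obel \cite{OSW} asked how ${\bf R}(p\to q)$ depends on $d$. They found the limiting behavior for fixed $(p,q)$, and they showed that at the Stein--Tomas endpoint the norm exceeds its radial counterpart by at most $O(d^{1/2})$. Their bounds for general functions come from $L^2$ theory, which is unavailable once $c<4d/(d+1)$. In that region we know of no earlier bound with controlled dependence on $d$. Our main result gives the exact order of magnitude on half of the interval between the Stein--Tomas exponent and the conjectured one.

\begin{theorem}\label{main}
For every $\eps\in(0,1)$ there exist $d_0$ and $C$, depending only on $\eps$, with the following property. Let $d\ge d_0$, and let $p$ and $q\ge1$ be given by \eqref{param}, where
\[
3+\eps\le c\le4,\qquad \gamma\ge\frac{c(4-c)}{c-2}+\eps .
\]
Then
\[
C^{-1}\sigma(\Sp^{d-1})^{\frac1q-\frac1p}d^{\frac{2-c}4}\le{\bf R}(p\to q;\mathrm{rad})\le{\bf R}(p\to q)\le C\sigma(\Sp^{d-1})^{\frac1q-\frac1p}d^{\frac{2-c}4}.
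\]
\end{theorem}

All $q\in[1,p]$ are allowed. In particular ${\bf R}(p\to p)$ is comparable to $d^{(2-c)/4}$, so it is bounded independently of $d$. At the Stein--Tomas value of $p$, the theorem removes the loss $d^{1/2}$ of \cite{OSW} for $q\le2-\eps/d$. It does not reach $2<c\le3$ or the scaling line $q=\frac{d-1}{d+1}p'$. Nor does it settle the conjecture, discussed in \cite{OSW}, that constants are exact maximizers at the Stein--Tomas endpoint.

The proof needs decoupling with constants independent of the dimension, which is our second main result. Fix $0\le\phi_1\in C_c^\infty((-1,1))$ with $\sum_{n\in\Z}\phi_1(\xi-n)^2=1$, and put $\phi(\xi)=\prod_i\phi_1(\xi_i)$. Let $D=-i\nabla$ and $U(t)=e^{it\Delta/2}$. The \emph{spectrum} of a function is the support of the multiplier variable $\xi$ in its expansion into the waves $e^{ix\cdot\xi}$.

\begin{theorem}\label{dec}
For every $\eps>0$ there exist $d_0$ and $C$, depending only on $\eps$, with the following property. Let $d\ge d_0$ and $2\le P\le2+2/d$. Let $K$ be a power of two, and let $u=U(t)\psi$, where $\psi\in L^2(\R^d)$ has spectrum in $\{|\xi|\le\sqrt d\}$. Then
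\[
\|u\|_{L^P([0,K^2]\times\R^d)}\le CK^\eps\Big(\sum_{\theta\in\Z^d}\|\phi(KD-\theta)u\|^2_{L^P([0,K^2]\times\R^d)}\Big)^{1/2}.
\]
\end{theorem}

In fixed dimension this range is due to Bourgain \cite{Bo}, and Bourgain and Demeter \cite{BD} reached $P=2+4/d$.

The scheme of both proofs is the broad--narrow method of \cite{BG}. As in \cite{Gu}, narrow means close to a $k$-plane, and the narrow part is handled by decoupling. The usual form of the method cannot give uniform constants. It passes through one scale for every intermediate dimension, and it selects a transversal tuple from exponentially many caps. At exponents $2+O(1/d)$ we can afford to lose $C^d$ in an $L^\infty$ estimate, but essentially nothing in an $L^2$ estimate. We therefore never select caps. We split the solution by exact $L^2$ partitions of unity, and we read off the narrow plane from the local stress tensor. The multilinear estimates of \cite{BCT} are replaced by the next result, in which $\lambda_1\ge\lambda_2\ge\cdots$ denote eigenvalues and $\Div$ is the row-wise divergence.

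\begin{proposition}\label{tensor}
Let $\eps d\le k<m\le d$, and let $J$ be a compact interval. Let
\[
A(\tau,y)=\begin{pmatrix}a&b^T\\ b&A'\end{pmatrix},\qquad (\tau,y)\in J\times\R^m,
\]
be a smooth field of positive semidefinite matrices of size $1+m$, whose spectrum in $y$ lies in $[-2,2]^m$. Suppose that
\[
\tr A\le C_0d\,a,\qquad \sup_{\tau}\int a\,dy\le\mu,\qquad \iint|\Div A|\,dy\,d\tau\le C_0\sqrt d\,\mu .
\]
Then $\iint a^{1/k}\lambda_{k+1}(A')\,dy\,d\tau\le C\mu^{1+1/k}$, where $C$ depends only on $\eps$ and $C_0$.
\end{proposition}

We derive this from Serre's inequality \cite{Se}, whose sharp constant is essential here. The link between fields of bounded divergence and multilinear Kakeya estimates is not new; see De Philippis and Pigati \cite{DP}. Projected stress tensors appear in \cite{DP,FT}, and a virial approach to multilinear restriction appears in \cite{Ta2}. One more ingredient is needed for Theorem \ref{main}, because Tao's $\eps$-removal argument \cite{Ta1} depends on the dimension. Lemma \ref{global} takes its place.

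\subsection{Notation and preliminaries}
Constants $C$, and those implicit in $\lesssim$ and $\simeq$, may depend on $\eps$ and on the auxiliary parameters $L,j,C_0$. They never depend on $d$, on other dimensions, or on any scale. We take $d$ large. From now on $\widehat f$ is the unitary Fourier transform associated with $e^{ix\cdot\xi}$. We work on the adjoint side, with exponents
\[
\frac1P=\frac12-\frac c{4d},\qquad\frac1Q=\frac12-\frac\gamma{4d},\qquad0\le\gamma\le c\le5 ,
\]
so that $2\le Q\le P\le4$. The Riesz--Thorin theorem, with parameter $c/(2d)$, gives the following principle.

\smallskip
\noindent(I) \emph{If a linear map is a contraction on $\ell^2L^2$ and has norm at most $M^d$ on $\ell^aL^\infty$ for all $2\le a\le\infty$, then its norm on $\ell^QL^P$ is at most $M^{c/2}$.}
\smallskip

In $\R^m$, $m\le d$, put $B(L)=\{|\xi|\le L\sqrt d\}$. Comparison with a Gaussian gives $|B(L)|\le C^dL^m$, with $C$ absolute. Hence $B(L)$ contains at most $C^dL^m$ lattice points when $L\ge1$. Integration by parts gives
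\begin{equation}\label{kernel}
\Big|\int e^{ix\cdot\xi}M(\xi)\,d\xi\Big|\le\prod_i(1+x_i^2)^{-1}\sum_{\beta\in\{0,2\}^m}\|\partial^\beta M\|_1 .
\end{equation}
Call $M$ \emph{tame} if it is supported in $B(C)$ and $|\partial^\beta M|\le C^d$ for $\beta\in\{0,1,2\}^m$. Then $M(D)$ has norm at most $C^d$ on $L^\infty$. The cutoff $\eta_L={\bf 1}_{B(L+1)}*\phi^2$ takes values in $[0,1]$, equals $1$ on $B(L)$, and vanishes off $B(L+2)$. The functions $\phi$, $\eta_L$ and $\eta_Le^{-it|\xi|^2/2}$, $|t|\le1$, are tame. For the last one, use $\prod(2+\xi_i^2)\le2^me^{|\xi|^2/2}$.

Fix an even function $\chi_1>0$ on $\R$ with spectrum in $[-1,1]$ such that
\[
\int\chi_1^2=1,\qquad\chi_1\lesssim(1+x^2)^{-10},\qquad|\chi_1^{(i)}|\lesssim\chi_1\quad(i\le3).
\]
For instance, convolve $(1+x^2)^{-10}$ with a nonnegative even Schwartz function with that spectrum, and normalize. Put $\chi(x)=\prod_i\chi_1(x_i)$. At a scale $r\ge1$, set
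\[
\chi_y(x)=\chi(x/r-y),\qquad X_y(t)=U(t)\chi_yU(-t).
\]
By Poisson summation, $\sum_{y\in\Lambda}\chi_y^2=1$ for each translate $\Lambda$ of $\Z^m$. Define
\[
\cS_t(f_y)=\eta_L(D)\sum_{y\in\Lambda}X_y(t)f_y .
\]
If $\psi$ has spectrum in $B(L)$, then
\begin{equation}\label{synth}
U(t)\psi=\cS_t\big(U(t)\chi_y\psi\big),\qquad U(t)\chi_y\psi=X_y(t)U(t)\psi .
\end{equation}
Finally, let $K$ be a power of two, write $\phi_\theta=\phi(KD-\theta)$, and set
\[
[f]_K=\Big(\sum_{\theta\in\Z^m}\|\phi_\theta f\|_P^Q\Big)^{1/Q}.
\]
We write $[u]_{K,I}$ when the $L^P$ norms are taken over $I\times\R^m$.

\begin{lemma}\label{basic}
Let $K\le r$.
\begin{itemize}
\item[(a)] If the spectrum of $f$ lies in a translate of $B(L)/K$, then $\|U(t)f\|_P\simeq\|f\|_P$ for $|t|\le K^2$. If it lies in $B(L)$, then $\|f\|_\infty\le C^d\|f\|_2$ and $\|f\|_P\lesssim\|f\|_2$.
\item[(b)] If at most $N$ of the $\phi_\theta f$ are nonzero, then $\|f\|_P\lesssim N^{c/2d}[f]_K\lesssim N^{c/d}\|f\|_P$.
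\item[(c)] Rotating the coordinates changes $[f]_K$ by a bounded factor.
\item[(d)] $\sum_{y\in\Lambda}[X_y(t)f]_K^P\lesssim[f]_K^P$.
\item[(e)] If $|t|\le r$, then $\|\cS_t(f_y)\|_\infty\le C^d\sup_y\|f_y\|_\infty$ and $\|\cS_t(f_y)\|_P^P\lesssim\sum_y\|f_y\|_P^P$.
\item[(f)] If $f$ has spectrum in $B(1)$, then $(\sum_{y\in\Lambda}\|\chi_yf\|_2^P)^{1/P}\lesssim r^{mc/4d}K^{m\gamma/4d}[f]_K$.
\end{itemize}
Parts (b)--(e) also hold for functions of $t\in I$, with norms over $I\times\R^m$, provided $I\subset[-r,r]$ in (e).
\end{lemma}

\begin{proof}
The maps below are $L^2$ contractions. By (I), it suffices to bound them on $L^\infty$, uniformly in $t$.

Part (a) follows from tameness, scaling, Galilean invariance and the bound for $|B(L)|$. For (b), use the maps $(f_\theta)\mapsto\sum\phi_\theta f_\theta$ and $f\mapsto(\phi_\theta f)$, restricted to the $N$ relevant indices. Their $L^\infty$ norms are at most $C^dN$. For (c), compose the first map with the rotated version of the second. The resulting operator matrix has at most $C^d$ nonzero entries in each row and column.

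The operator $X_y(t)$ is a superposition of modulated translations with total mass at most $C^d$. It moves each frequency coordinate by at most $1/r$. The argument for (c) therefore applies to
\[
(f_{\theta'})\mapsto\Big(\phi_\theta X_y(t)\sum_{\theta'}\phi_{\theta'}f_{\theta'}\Big)_{\theta,y}.
\]
It bounds this map from $\ell^QL^P$ to $\ell^Q_\theta\ell^P_yL^P$, and Minkowski's inequality gives (d).

The kernel of $X_y(t)\eta_L(D)$ is
\[
k_y(x,x')=(2\pi)^{-m}\int e^{i(x-x')\cdot\xi}\,\big(U(t/r^2)\chi\big)\Big(\frac{x-t\xi}r-y\Big)\,\eta_L(\xi)\,d\xi .
\]
The one-dimensional factors of $U(t/r^2)\chi$, and their first two derivatives, are $O((1+x^2)^{-1})$. Since $|t|/r\le1$, \eqref{kernel} gives $\sum_y|k_y(x,x')|\le C^d\prod_i(1+(x_i-x_i')^2)^{-1}$. Taking adjoints proves (e).

For (f), the spectra of the functions $\chi_y\phi_\theta f_\theta$ overlap at most $C^d$ times, and only $N\le C^dK^m$ indices occur. Thus
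\[
\Big\|\chi_y\sum_\theta\phi_\theta f_\theta\Big\|_2\le C^dr^{m/2}N^{1/2-1/a}\|(f_\theta)\|_{\ell^aL^\infty}.
\]
Interpolate this with the $L^2$ bound.
\end{proof}

\subsection{Outline of the paper}
In \S\ref{sT} we prove Proposition \ref{tensor} and apply it to the Schr\"odinger equation. The resulting broad--narrow decomposition is constructed in \S\ref{sB}. Theorem \ref{dec} is proved in \S\ref{sD}, and Theorem \ref{main} in \S\ref{sM}.

\section{Positive tensors and the proof of Proposition \ref{tensor}}\label{sT}

Let $M$ be an integrable field of positive semidefinite symmetric matrices of size $k+1$ on $\R^{k+1}$, whose divergence is a finite measure. Serre's inequality states that
\begin{equation}\label{serre}
\int(\det M)^{1/k}\le\frac{\|\Div M\|^{1+1/k}}{(k+1)\,\sigma(\Sp^k)^{1/k}}\lesssim k^{-1/2}\|\Div M\|^{1+1/k},
\end{equation}
where $\|\Div M\|$ is the total Euclidean variation. This is \cite[Theorem 2.3]{Se}, extended from balls to the whole space by mollification and cutoff.

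\begin{proof}[Proof of Proposition \ref{tensor}]
Extend $A$ by zero outside $J$. Its first column has length at most $\sqrt{a\tr A}\lesssim\sqrt d\,a$. Hence $\|\Div A\|\lesssim\sqrt d\,\mu$, boundary terms included.

Let $H\subset\R^m$ be a $k$-dimensional subspace, and let $A_H$ be the compression of $A$ to $\R\oplus H$. For $x\in H$ put
\[
M(\tau,x)=\int_{H^\perp}A_H(\tau,x+x')\,dx' .
\]
Then $\|\Div M\|\le\|\Div A\|$. Let $g=(\det A_H)^{1/(k+1)}$ and $g_0=(\det M)^{1/(k+1)}$. Minkowski's determinant inequality gives $\int_{H^\perp}g\le g_0$.

For each vector $e$, the function $x'\mapsto\langle A_H(\tau,x+x')e,e\rangle$ is nonnegative and has spectrum in $B(2)$. Its supremum is therefore at most $C^d$ times its integral. So $A_H\le C^dM$ as matrices, and $g\le C^dg_0$. Since $k\ge\eps d$, it follows that $\int_{H^\perp}g^{1+1/k}\lesssim g_0^{1+1/k}$. By \eqref{serre},
\begin{equation}\label{proj}
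\iint(\det A_H)^{1/k}\,dy\,d\tau\lesssim\mu^{1+1/k}.
\end{equation}

Now let $H$ be the range of a standard Gaussian $m\times k$ matrix $G$. At a point where $a>0$, put $\Sigma=A'-bb^T/a\ge0$. By interlacing, $\Sigma\ge\lambda_{k+1}(A')\Pi$ for some orthogonal projection $\Pi$ of rank $k$. Hence
\[
\det A_H=a\,\frac{\det G^T\Sigma G}{\det G^TG}\ge a\,\lambda_{k+1}(A')^k\,\frac{\det G^T\Pi G}{\det G^TG}.
\]
The numerator is distributed as a product of chi-square variables with $1,\dots,k$ degrees of freedom. The expectation of its logarithm is thus at least $\log k!-Ck$. By the inequalities of Hadamard and Jensen, $\mathbb E\log\det G^TG\le k\log m$. Another use of Jensen's inequality gives
\[
\mathbb E(\det A_H)^{1/k}\gtrsim\frac km\,a^{1/k}\lambda_{k+1}(A').
\]
Averaging \eqref{proj} completes the proof.
\end{proof}

Given $k$ and $K$, define the \emph{broad mass} of $w\in L^2(\R^m)$ by
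\[
\cF(w)=\min_W\int_{\dist(\xi,W)\ge\sqrt d/K}|\widehat w|^2\,d\xi,
\]
where $W$ runs over the $k$-dimensional linear subspaces. Take for $W$ the span of the top $k$ eigenvectors of the second moment matrix of $|\widehat w|^2$. Chebyshev's inequality then gives
\begin{equation}\label{cheb}
\cF(w)\le\|w\|_2^2,\qquad\cF(w)\le K^2\lambda_{k+1}\Big(\int\xi\otimes\xi\,|\widehat w|^2\Big).
\end{equation}

\begin{lemma}\label{kakeya}
Let $\eps d\le k<m\le d$ and $T\le r^2$, and let $\psi\in L^2(\R^m)$ have spectrum in $B(L)$. Then
\[
\int_0^{T/r}\!\!\int_{\R^m}\cF\big(\chi_yU(r\tau)\psi\big)^{1+1/k}\,dy\,d\tau\lesssim K^2\|\psi\|_2^{2+2/k}.
\]
\end{lemma}

\begin{proof}
For $u=U(t)\psi$ put
\[
\rho=|u|^2,\qquad {\bf j}=\operatorname{Im}\bar u\nabla u,\qquad S=\operatorname{Re}\nabla u\otimes\nabla\bar u-\tfrac14\nabla^2\rho .
\]
These satisfy $\partial_t\rho+\operatorname{div}{\bf j}=0$ and $\partial_t{\bf j}+\Div S=0$. Let $w=\chi_yu(r\tau)$ and $A=\int(1,\xi)\otimes(1,\xi)|\widehat w|^2d\xi$. Expanding $\nabla w$ and integrating by parts, we find $a=\int\chi_y^2\rho$, $b=\int\chi_y^2{\bf j}$, and
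\begin{equation}\label{stress}
A'=\int\chi_y^2S\,dx+r^{-2}\int\rho(x)\,M(x/r-y)\,dx,
\end{equation}
where
\[
M=\tfrac12(\nabla\chi\otimes\nabla\chi-\chi\nabla^2\chi)=-\tfrac12\chi^2\nabla^2\log\chi .
\]
In particular the spectrum of $A$ in $y$ lies in $[-2,2]^m$. Since $\chi$ is a product, $M$ is diagonal, and $|\Div M|\lesssim\sqrt d\,\chi^2$. By the conservation laws, only the last term of \eqref{stress} contributes to the divergence in $(\tau,y)$. Hence $|\Div A|\lesssim\sqrt d\,r^{-2}a$.

We also have $\int a\,dy=\|\psi\|_2^2$. The spectrum of $w$ lies in $B(L+1)$, so $\tr A\lesssim d\,a$. Now apply Proposition \ref{tensor} and \eqref{cheb}.
\end{proof}

\section{A broad--narrow decomposition}\label{sB}

Let ${\bf D}_m(K)$ be the least constant such that
\[
\|u\|_{L^P([0,K^2]\times\R^m)}\le{\bf D}_m(K)\,[u]_{K,[0,K^2]}
\]
whenever $u=U(t)\psi$ and $\psi\in L^2(\R^m)$ has spectrum in $B(1)$. By Minkowski's inequality, the same bound holds on any interval whose length is a multiple of $K^2$. If $L$ is a power of two, scaling shows that the constant for spectrum in $B(L)$ is ${\bf D}_m(LK)$. Lemma \ref{basic}(b) gives the trivial bound
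\begin{equation}\label{trivial}
{\bf D}_m(K)\lesssim K^{mc/2d}.
\end{equation}

\begin{proposition}\label{split}
Let $\eps d\le k<m\le d$, and suppose that ${\bf D}_k(K')\le C_0K'^\beta$ for all $K'$, where $0\le\beta\le10$. Let $2\le P_0\le P$ and
\[
e=\frac1{P_0}\Big(1-k\Big(\frac{P_0}2-1\Big)\Big)_+ .
\]
Let $j\ge1$, and let $K\ge2$ and $T$ be powers of two with $K^2\le T\le K^{2^j}$. If $\psi\in L^2(\R^m)$ has spectrum in $B(L)$, then $u=U(t)\psi$ splits on $[0,T]\times\R^m$ as $u_1+u_2$, with
\[
\|u_1\|_P\lesssim K^\beta[u]_{K,[0,T]},\qquad\|u_2\|_{P_0}\lesssim K^jT^e\,\cF(\psi)^{1/2}.
\]
\end{proposition}

\begin{proof}
We may assume that $L$ is a power of two. Let $W$ attain $\cF(\psi)$. Let $\Pi_W=\eta_1(KD_{W^\perp})$, acting in the variables of $W^\perp$. By (I), this operator is bounded on $L^P$. It commutes with every $\phi_\theta$, so it is also bounded for $[\,\cdot\,]_K$. Write $u=n+v$, where $n=\Pi_Wu$. Then $\mu:=\|v(0)\|_2^2\le\cF(\psi)$.

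We first show that
\begin{equation}\label{narrow}
\|n\|_{L^P([0,T]\times\R^m)}\lesssim K^\beta[u]_{K,[0,T]}.
\end{equation}
By Lemma \ref{basic}(c) and Minkowski's inequality, we may suppose that $W=\R^k\times\{0\}$ and that the time interval is $[0,K^2]$. The $W^\perp$-spectrum of $n$ lies in $B(3)/K$. By Lemma \ref{basic}(a), the evolution in the $W^\perp$ variables can be removed or restored at bounded cost in $L^P$. Remove it, and decouple on each slice parallel to $W$, with constant ${\bf D}_k(LK)\lesssim K^\beta$. Integrate over the slices by Minkowski's inequality, and restore the evolution. Finally, only $C^d$ caps occur in the $W^\perp$ variables, and Lemma \ref{basic}(b) separates them at bounded cost. This proves \eqref{narrow}.

We now use induction on $j$, for all $L$ at once. If $j=1$, then $T=K^2$, and we take $u_1=n$ and $u_2=v$. Lemma \ref{basic}(a) gives $\|v\|_{P_0}\lesssim K\mu^{1/2}$.

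Let $j\ge2$ and $r=K^{2^{j-1}}$. By the induction hypothesis we may assume $r<T\le r^2$. Cut $[0,T]$ into intervals $I$ of length $r$. For each $I$ choose a time $t_I\in I$ and a lattice $\Lambda_I$ for which the sum
\[
\sum_{y\in\Lambda_I}\cF_{I,y}^{\,1+1/k},\qquad\cF_{I,y}:=\cF(\chi_yv(t_I)),
\]
does not exceed its average over all such choices. By Lemma \ref{kakeya} and \eqref{cheb},
\[
\sum_{I,y}\cF_{I,y}^{\,1+1/k}\lesssim K^2\mu^{1+1/k},\qquad\sum_{I,y}\cF_{I,y}\le\frac Tr\mu,\qquad\cF_{I,y}\le\mu .
\]
H\"older's inequality gives
\begin{equation}\label{masses}
\sum_{I,y}\cF_{I,y}^{P_0/2}\lesssim K^2(T/r)^{eP_0}\mu^{P_0/2}.
\end{equation}

The solution $v_{I,y}=U(t-t_I)\chi_yv(t_I)$ has spectrum in $B(2L)$, and its broad mass is $\cF_{I,y}$ at all times. Split it on $I$ as $v_{I,y,1}+v_{I,y,2}$ by the induction hypothesis. For $t\in I$ set
\[
u_1=n+\cS_{t-t_I}(v_{I,y,1}),\qquad u_2=\cS_{t-t_I}(v_{I,y,2}).
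\]
By \eqref{synth}, $u=u_1+u_2$. By Lemma \ref{basic}(e), then (d), and then Minkowski's inequality,
\[
\|u_1-n\|_P^P\lesssim K^{\beta P}\sum_{I,y}[v_{I,y}]_{K,I}^P\lesssim K^{\beta P}\sum_I[v]_{K,I}^P\lesssim K^{\beta P}[u]_{K,[0,T]}^P .
\]
By Lemma \ref{basic}(e) with exponent $P_0$, and by \eqref{masses},
\[
\|u_2\|_{P_0}^{P_0}\lesssim(K^{j-1}r^e)^{P_0}\sum_{I,y}\cF_{I,y}^{P_0/2}\lesssim(K^jT^e)^{P_0}\mu^{P_0/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{dec}}\label{sD}

Theorem \ref{dec} is the case $\alpha=1$, $\gamma=0$, $c\le2$ of the following statement.

\begin{proposition}\label{decgen}
Let $\eps\in(0,1)$, $0<\alpha\le1$ and $m\le\alpha d$, where $d$ is large in terms of $\eps$. Then
\[
{\bf D}_m(K)\lesssim K^{\beta_0+\eps},\qquad\beta_0=\frac{\alpha\gamma}4+\Big(\frac{\alpha c}2-1\Big)_+ .
\]
\end{proposition}

\begin{proof}
It suffices to obtain the exponent $\beta_0+13\eps$ for small $\eps$. Let $h=\lceil\eps d\rceil\le2\eps d$ and $\beta_i=\beta_0+10\eps+i\eps^2$. We show by induction on $i\ge2$ that
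\[
{\bf D}_m(K)\lesssim K^{\beta_i}\qquad\text{for all }m\le\min(\alpha d,ih).
\]
Only $i\le1/\eps+2$ is needed, so the number of steps does not depend on $d$. If $m\le2h$, the claim follows from \eqref{trivial}. Otherwise put $k=m-h\ge\eps d$. The induction hypothesis gives ${\bf D}_k(K)\lesssim K^{\beta_{i-1}}$.

Fix $j$ with $j2^{1-j}\le\eps^2$. Given a large power of two $K_0$, let $K$ be the least power of two with $K^{2^{j-1}}\ge K_0$. Then $K^j\lesssim K_0^{\eps^2}$. Let $\psi$ have spectrum in $B(1)$, and put $T=r=K_0^2$. Write $u=U(t)\psi$ in the form \eqref{synth}, and apply Proposition \ref{split} with $P_0=P$ to each $\chi_y\psi$. Lemma \ref{basic}(d),(e) yields
\begin{equation}\label{twoterms}
\|u\|_{L^P([0,T]\times\R^m)}\lesssim K^{\beta_{i-1}}[u]_{K,[0,T]}+K^jT^e\Big(\sum_y\|\chi_y\psi\|_2^P\Big)^{1/P}.
\end{equation}

For the first term, the change of frequency $\xi\mapsto K\xi-\theta$ turns $\phi(KD-\theta)u$ into a solution with spectrum in $B(1)$ on $[0,(K_0/K)^2]$. It maps the caps of scale $K_0$ to those of scale $K_0/K$. Each cap of scale $K_0$ meets at most $4^m$ caps of scale $K$. Hence, by Lemma \ref{basic}(b),
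\[
[u]_{K,[0,T]}\lesssim{\bf D}_m(K_0/K)\,[u]_{K_0,[0,T]}.
\]

By Lemma \ref{basic}(a), $[\psi]_{K_0}\lesssim T^{-1/P}[u]_{K_0,[0,T]}$. Together with Lemma \ref{basic}(f), this bounds the second term of \eqref{twoterms} by
\[
CK^j\,T^{e-1/P+mc/4d}\,K_0^{m\gamma/4d}\,[u]_{K_0,[0,T]}.
\]
Now $e-1/P=-\min(1/P,kc/4d)$, so that
\[
2\Big(e-\frac1P+\frac{mc}{4d}\Big)=\max\Big(\frac{mc}{2d}-\frac2P,\ \frac{hc}{2d}\Big)\le\Big(\frac{\alpha c}2-1\Big)_++10\eps .
\]
We conclude that
\[
{\bf D}_m(K_0)\le CK^{\beta_{i-1}}{\bf D}_m(K_0/K)+CK_0^{\beta_i}.
\]
When $K_0$ exceeds a constant, $CK^{\beta_{i-1}}\le\frac12K^{\beta_i}$. For smaller $K_0$ we use \eqref{trivial}. Induction on $K_0$ gives ${\bf D}_m(K_0)\lesssim K_0^{\beta_i}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sM}

Let $c_*\in[3+\eps,4]$ be the value of $c$ in the theorem. By H\"older's inequality on the sphere, it suffices to prove the upper bound when
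\[
\gamma=\frac{c_*(4-c_*)}{c_*-2}+\eps .
\]
Note that $\gamma\le c_*$. We keep this $\gamma$ fixed and let $c$ vary in $[c_*,5]$. For a function $f$ on a sphere $\Sigma\subset\R^d$ of radius $V\ge10\sqrt d$, put
\[
Ef(z)=(2\pi)^{-(d-1)/2}\int_\Sigma e^{iz\cdot\xi}f(\xi)\,d\sigma(\xi).
\]
Let $H(c)$ be the statement that
\[
\|Ef\|_P\lesssim V^{1/P}\|f\|_Q
\]
for all such spheres and all $f$ supported within distance $\sqrt d$ of a point of $\Sigma$. We prove $H(5)$, and then lower $c$ in steps whose size depends only on $\eps$.

\subsection{Dispersion and rescaling}
In $H(c)$ we may assume that $\Sigma=\{|\xi+Ve_d|=V\}$ and that $f$ is supported in $B(1)$. Write $z=(x,z_d)$, $\xi=(\xi',\xi_d)$ and $\omega=(V^2-|\xi'|^2)^{1/2}$. Define
\[
\cE g(z)=(2\pi)^{-(d-1)/2}\int_{\R^{d-1}}e^{i(x\cdot\xi'+z_d(\omega-V))}\eta_1(\xi')g(\xi')\,d\xi' .
\]
Then $Ef=\cE g$ with $g=fV/\omega$. Since $|B(1)|\le C^d$, H\"older's inequality gives $\|g\|_2\lesssim\|f\|_Q$. For every $g$ we have $\|\cE g(\cdot,z_d)\|_2\le\|g\|_2$.

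The convolution kernel $\mathcal K$ of $\cE\cE^*$ satisfies
\begin{equation}\label{disp}
|\mathcal K(z)|\le C^d(1+|z_d|/V)^{-(d-1)/2}.
\end{equation}
For $|z_d|\le V$ this is the volume bound. For $|z_d|\ge V$, let
\[
\Phi(z)=\int_{|\zeta|=V}e^{iz\cdot\zeta}d\sigma=(2\pi)^{d/2}V^{d-1}(V|z|)^{1-d/2}J_{d/2-1}(V|z|).
\]
The estimate $|J_\nu(s)|\lesssim\nu^{1/6}s^{-1/2}$, valid for $\nu\ge1$ and $s>0$ \cite[Lemma 5]{OSW}, gives
\[
|\Phi|+V^{-1}|\partial_d\Phi|\le C^d(|z_d|/V)^{-(d-1)/2}.
\]
Since $\Phi=2\int_{|\xi'|<V}e^{ix\cdot\xi'}\cos(z_d\omega)(V/\omega)\,d\xi'$, we have
\[
\int e^{ix\cdot\xi'+iz_d\omega}\eta_1^2\,d\xi'=\frac12\Big(\frac{\eta_1^2\omega}V\Big)(D_x)\Phi-\frac i{2V}\,\eta_1^2(D_x)\partial_d\Phi .
\]
Both multipliers are tame, by Cauchy's estimates for $\omega/V$ on unit polydiscs. This proves \eqref{disp}.

Put $t=z_d/V$. By \eqref{disp} and interpolation, convolution in $x$ with $\mathcal K(\cdot,Vt)$ maps $L^{P'}$ to $L^P$ with norm $O((1+|t|)^{-c(d-1)/4d})$. For $c=5$, Young's inequality in $t$ and the $TT^*$ argument give $H(5)$.

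Next, $H(c)$ implies that, for every $f$ on $\Sigma$ and every $K\ge2$,
\begin{equation}\label{caps}
[Ef]_K\lesssim V^{1/P}K^{-(c+\gamma-4)/4}\|f\|_Q .
\end{equation}
Indeed, $\phi(K\xi-\theta)f$ is supported within distance $\varrho\sqrt d$ of a point of $\Sigma$, where $\varrho=2/K$. Dilating by $1/\varrho$ and applying $H(c)$ produces the factor $V^{1/P}\varrho^{(d-1)/Q'-(d+1)/P}$. Here
\begin{equation}\label{expo}
\frac{d-1}{Q'}-\frac{d+1}P=\frac{c+\gamma-4}4+\frac{c-\gamma}{4d}.
\end{equation}
Now sum in $\theta$, using $\sum_\theta\phi(K\xi-\theta)^Q\le1$.

\subsection{A global bound for the broad mass}
From now on the windows $\chi_y$ and the broad mass $\cF$ are those of $\R^d$.

\begin{lemma}\label{global}
Let $d/3+1\le k<d$, and let $d$ and $r$ exceed a suitable constant. If $Y\subset\R^d$ is measurable with $|Y|\le Vr^{d/3}$, and $\|g\|_2\lesssim1$, then
\[
\int_Y\cF(\chi_y\cE g)^{k/(k-1)}\,dy\lesssim K^2Vr^{k/(k-1)}.
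\]
\end{lemma}

\begin{proof}
We first work in one slab. Let $T=r^3$ and $J_l=[lT,(l+1)T)$ for $l\in\Z$. We claim that, for every $h\in L^2(\R^{d-1})$,
\begin{equation}\label{slab}
\int_{ry_d/V\in J_l}\cF(\chi_y\cE h)^{k/(k-1)}\,dy\lesssim K^2V\big(r\|h\|_2^2\big)^{k/(k-1)}.
\end{equation}
The function $G=e^{iVz_d}\cE h$ solves the Helmholtz equation, so its stress tensor $S$ is divergence-free. Let $w=\chi_yG$. By \eqref{stress},
\[
\Big|\Div_y\int\zeta\otimes\zeta\,|\widehat w|^2\Big|\lesssim\sqrt d\,r^{-2}\|w\|_2^2 .
\]
Write $y=(y',V\tau)$ and
\[
A(\tau,y')=\int(\zeta_d/V,\zeta')\otimes(\zeta_d/V,\zeta')\,|\widehat w|^2\,d\zeta .
\]
The same bound holds for the divergence of $A$ in $(\tau,y')$. On the spectrum of $w$ we have $|\zeta'|\le4\sqrt d$ and $|\zeta_d-V|\le V/2$. Therefore $a\simeq\|w\|_2^2$ and $\tr A\lesssim d\,a$. Also $\int\|w\|_2^2\,dy'\le r\|h\|_2^2$, and $\tau$ ranges over an interval of length $r^2$. So Proposition \ref{tensor} applies, with $(m,k)$ replaced by $(d-1,k-1)$.

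Take for $W$ the span of $e_d$ and the top $k-1$ eigenvectors of $A'$. As in \eqref{cheb}, we get $\cF(\chi_y\cE h)\lesssim\min(a,K^2\lambda_k(A'))$. This proves \eqref{slab}.

To sum over slabs we use the smallness of $Y$. Let
\[
Y_l=\{y\in Y:ry_d/V\in J_l\},\qquad w_l=\int_{Y_l}\chi_y^2\,dy,\qquad S_l=w_l^{1/2}\cE .
\]
We regard $S_l$ as a map into $L^2(dx\,dt)$, where $t=z_d/V$. Then
\[
w_l\lesssim(1+\dist(t,J_l)/r)^{-39},\qquad\iint w_l\,dx\,dt=r^d|Y_l|/V\le r^{4d/3}.
\]
In particular $\|S_l\|\lesssim T^{1/2}$.

Suppose that $|l-l'|\ge2$, and let $\Delta=\dist(J_l,J_{l'})\ge r^3|l-l'|/2$. The part of $S_l$ where $\dist(t,J_l)>\Delta/3$ has norm $O(r^{1/2}(\Delta/r)^{-19})$, and likewise for $l'$. For the remaining parts, \eqref{disp} bounds the Hilbert--Schmidt norm of the composition by $C^dr^{4d/3}\Delta^{-(d-1)/2}$. Since $d$ and $r$ are large,
\[
\|S_lS_{l'}^*\|\lesssim|l-l'|^{-2}.
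\]

Let $B_l=(1+S_lS_l^*)^{-1/2}S_l$. These operators are contractions, and $\|B_lB_{l'}^*\|\le\|S_lS_{l'}^*\|$. Schur's test gives $\sum_l\|B_lg\|_2^2\lesssim1$. Put $g_l=B_l^*B_lg$. Then $S_l(g-g_l)=(1+S_lS_l^*)^{-1/2}B_lg$, so
\[
\sum_l\|g_l\|_2^2\lesssim1,\qquad\sum_l\int_{Y_l}\|\chi_y\cE(g-g_l)\|_2^2\,dy=V\sum_l\|S_l(g-g_l)\|_2^2\lesssim V .
\]
For $y\in Y_l$ we use
\[
\cF(\chi_y\cE g)\le2\cF(\chi_y\cE g_l)+2\|\chi_y\cE(g-g_l)\|_2^2 .
\]
The first term is summed by \eqref{slab}. The second is $O(r)$ pointwise, so it contributes $O(Vr^{1/(k-1)})$.
\end{proof}

\subsection{Lowering the exponent}
Assume $H(c)$. Let
\[
\kappa=\eps/48,\qquad\alpha=2(1+\kappa)/c,\qquad k=\lfloor\alpha d\rfloor,\qquad P_0=2k/(k-1).
\]
By Proposition \ref{decgen}, ${\bf D}_k(K)\lesssim K^\beta$ with $\beta=\gamma/(2c)+3\kappa$. The function $c+\gamma-4-2\gamma/c$ increases with $c$, and at $c_*$ it is at least $\eps/3=16\kappa$. Therefore
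\begin{equation}\label{gain}
\beta-\frac{c+\gamma-4}4\le-\kappa .
\end{equation}
As $d\to\infty$, $d(P-P_0)$ tends to $c\kappa/(1+\kappa)$, uniformly in $c$. So $d(P-P_0)\ge2\kappa$ for large $d$.

Fix $j$ with $(4j+2)2^{2-j}\le\kappa/8$, and put $s=\kappa2^{-j}$. We shall prove $H(\tilde c)$ whenever $\max(c_*,c-s/4)\le\tilde c\le c$. The corresponding exponent $\tilde P$ satisfies
\begin{equation}\label{Ps}
0\le d(P-\tilde P)\le s,\qquad d(\tilde P-P_0)\ge\kappa .
\end{equation}

Let $F=Ef=\cE g$, normalized as in \S5.1, with $\|f\|_Q=1$. Then $\|F\|_P^P\lesssim V$. Let $R$ be a power of two exceeding a large constant $R_0$, and let $\lambda=(2R)^{-d/2}$. We claim that
\begin{equation}\label{level}
\int_{\lambda<|F|\le R^{-d/2}}|F|^{\tilde P}\,dz\lesssim VR^{-s}.
\end{equation}

Let $K$ be the least power of two for which $r:=K^{2^j}\ge R^4$. We introduce an auxiliary Schr\"odinger evolution in $\R^d$. Since $|\xi|^2=-2V\xi_d$ on $\Sigma$, this evolution is a translation:
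\[
U(t)F(z)=F(z+tVe_d).
\]
Put $\psi_y=\chi_yF\in L^2(\R^d)$ and $Y=\{y:\|\psi_y\|_2>C_1^{-d}\lambda\}$. By Lemma \ref{basic}(a),(e), we can fix $C_1$ so that, for every lattice $\Lambda$ and $0\le t\le r$, the terms with $y\notin Y$ contribute at most $\lambda/2$ to
\[
U(t)F=\cS_t(U(t)\psi_y).
\]
H\"older's inequality gives $\int\|\psi_y\|_2^P\,dy\le r^{d(P/2-1)}\|F\|_P^P$, and $d(P/2-1)\le5$. Hence
\[
|Y|\lesssim C^d\lambda^{-P}r^5V\le C^dr^{d/4+7}V .
\]
Thus $|Y|\le Vr^{d/3}$ when $d$ and $R_0$ are large. By Lemma \ref{global} and averaging, there is a lattice $\Lambda$ with
\begin{equation}\label{lattice}
\sum_{y\in\Lambda\cap Y}\cF(\psi_y)^{P_0/2}\lesssim K^2Vr^{P_0/2}.
\end{equation}

For $y\in\Lambda\cap Y$, split $U(t)\psi_y=u_{y,1}+u_{y,2}$ on $[0,r]\times\R^d$ by Proposition \ref{split}. Here $e=0$. Let $G_i=\cS_t({\bf 1}_Y(y)u_{y,i})$ for $i=1,2$. By Lemma \ref{basic}(d),(e), together with \eqref{caps} and \eqref{gain},
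\[
r^{-1}\|G_1\|_P^P\lesssim K^{\beta P}[F]_K^P\lesssim VK^{-\kappa P}\le VR^{-8s}.
\]
By Lemma \ref{basic}(e), \eqref{lattice} and the choice of $j$, for large $d$,
\[
r^{-1}\|G_2\|_{P_0}^{P_0}\lesssim VK^{4j+2}r^{1/(k-1)}\lesssim VR^{\kappa/4}.
\]
Wherever $|U(t)F|>\lambda$, we have $|U(t)F|\le4\max(|G_1|,|G_2|)$. Averaging over $t\in[0,r]$ and using \eqref{Ps}, we bound the left side of \eqref{level} by a constant times
\[
\lambda^{\tilde P-P}\,r^{-1}\|G_1\|_P^P+R^{-d(\tilde P-P_0)/2}\,r^{-1}\|G_2\|_{P_0}^{P_0}\lesssim V\big(R^{s/2-8s}+R^{-\kappa/4}\big).
\]
This proves \eqref{level}.

Now sum over $R$. On the remaining set $|F|>(2R_0)^{-d/2}$, so that $|F|^{\tilde P}\lesssim|F|^P$ by \eqref{Ps}. We obtain $\|F\|_{\tilde P}^{\tilde P}\lesssim V$, which is $H(\tilde c)$. Starting from $H(5)$, at most $8/s+1$ steps lead to $H(c_*)$, with a constant depending only on $\eps$.

\subsection{Conclusion}
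Take $c=c_*$, so that $P=p'$ and $Q=q'$. Let $\Sigma$ be the sphere of radius $V=10\sqrt d$ centered at the origin. It meets at most $C^d$ caps of scale $K=2$. By Lemma \ref{basic}(b) and \eqref{caps},
\[
\|Ef\|_P\lesssim V^{1/P}\|f\|_Q\qquad\text{for all }f\in L^Q(\Sigma).
\]
Rescale to the unit sphere and use duality. In view of \eqref{expo},
\[
{\bf R}(p\to q)\lesssim(2\pi)^{\frac{d-1}2-\frac dP}\,V^{\frac{d+1}P-\frac{d-1}{Q'}}\simeq d^{\frac{4-c-\gamma}8}\simeq\sigma(\Sp^{d-1})^{\frac1q-\frac1p}d^{\frac{2-c}4},
\]
because $\sigma(\Sp^{d-1})^{1/d}\simeq d^{-1/2}$. This is the upper bound.

For the lower bound, let $\nu=d/2-1$ and $a=d/2-(d-1)/p$. For every $q$, \cite[\S3.2]{OSW} gives
\[
{\bf R}(p\to q;\mathrm{rad})=2\pi\,\sigma(\Sp^{d-1})^{\frac1q-\frac1p}\Big(\int_0^\infty|J_\nu(2\pi t)\,t^a|^{p'}dt\Big)^{1/p'}.
\]
By \cite[Proposition 3]{OSW}, if $-\nu-1/p'<a<1/2-1/p'$, then
\[
\Big(\int_0^\infty|J_\nu(t)t^a|^{p'}dt\Big)^{1/p'}\gtrsim30^a\,|p'(a-\tfrac12)+1|^{-1/p'}\,\nu^{a-\frac12+\frac1{p'}}.
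\]
Here $a$ is bounded and $a-\frac12+\frac1{p'}=\frac{2-c}4<0$, so the right side is comparable to $d^{(2-c)/4}$. The proof of Theorem \ref{main} is complete. \qed

\end{document}
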